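\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\bD}{\bar D}
\newcommand{\dd}{\mathsf{d}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\E{{\mathbb{E}}}
\allowdisplaybreaks

\title{Asymptotics of exclusion process and quasilinear PDE\\
in critical random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
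\noindent
We study the simple exclusion process on a two dimensional torus of size $N$,
driven by the divergence-free part of a spatial white noise of strength $\la$.
The noise is critical in this dimension.  We establish the hydrodynamic limit
on the time scale $N^2/\sqrt{1+\la^2\log N/2\pi}$, where $\la$ may tend to zero
arbitrarily slowly.  In the superdiffusive regime the limit is the porous medium
equation $\partial_t\rho=\na\cdot(|1-2\rho|\na\rho)$.  We also find the
corresponding limit of a general quasilinear PDE with smeared noise.  For fixed
$\la$, both results hold up to an error bounded by a power of $\la$.
\end{abstract}

\section{Introduction}

This paper concerns a conserved density in two dimensions which diffuses and is
carried by a frozen random flow.  We determine its large scale behavior for two
models, a quasilinear partial differential equation (PDE) and the simple exclusion
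process.  The noise is absent from the limit equation, but it changes the time
scale and produces a new nonlinear diffusion coefficient, which we compute.

\subsection{PDE with white noise drift in the critical dimension}

Let $\xi^\e$ be a spatial white noise smeared at scale $\e$, and consider
\begin{equation}\label{eq:pde}
\partial_t v=\De\{\fa(v)\}+\la\,\na\cdot\{\chi(v)\xi^\e\}.
\end{equation}
In one dimension, Landim, Pacheco, Sethuraman and Xue \cite{LPSX} derived such an
equation from the zero-range process in a Sinai-type environment.  Funaki, Hoshino,
Sethuraman and Xie \cite{FHSX} constructed its limit as $\e\downarrow0$ by
paracontrolled calculus; see \cite{FX} for global solutions and \cite{HLS} for a
tagged particle.  As observed in \cite{FHSX}, the regularity predicted for $v$ in
dimension $d$ is just below $1-\frac d2$, which confines that approach to $d=1$.
For $d=2$ the equation is critical.  Every scale between $\e$ and $1$ contributes,
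and the local theories of singular stochastic PDEs do not apply.

We take $d=2$, $\T^2=\R^2/\Z^2$ and
$$
\xi^\e=-J\na(\varrho^\e*\Psi),
$$
where $J$ is the rotation by $\pi/2$, $\Psi$ is the Gaussian free field on $\T^2$,
and $\varrho^\e=\e^{-2}\varrho(\cdot/\e)$ for a smooth radial probability density
$\varrho$ supported in the unit disc.  Thus $\xi^\e$ is the smeared
divergence-free, mean zero part of a vector valued white noise.  We fix a compact
interval $I$ and assume that $\fa,\chi\in C^2(I)$ and $\fa'>0$.  Constants solve
\eqref{eq:pde}.  Hence, by the maximum principle, an initial value taking values in
$I$ gives a global weak solution with values in $I$ and square integrable gradient.

The linear case $\fa(v)=\chi(v)=v$ describes a Brownian particle in the curl of the
free field, and is now well understood.  T\'oth and Valk\'o \cite{TV} proved
superdiffusive bounds and conjectured a mean square displacement of order
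$t\sqrt{\log t}$.  This was shown up to powers of $\log\log t$ in \cite{CHT}.
Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} obtained the exact order for small
$\la$, and Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved a quenched invariance
principle for every $\la$.  The weak coupling regime $\la^2\asymp1/|\log\e|$ is
treated in \cite{YY}.  For nonlinear critical equations driven by space-time noise,
see \cite{DG} and \cite{CKM}.

\subsection{Exclusion process in incompressible random environment}

Let $\T_N^2=(\Z/N\Z)^2$.  On its faces take the mean zero discrete Gaussian free
field, with covariance $\la^2$ times the inverse of the graph Laplacian.  For an
oriented edge $(y,z)$, let $b(y,z)$ be the value on its right minus the value on
its left.  Equivalently, $b$ is a family of independent $N(0,\la^2)$ edge variables
conditioned to have zero divergence and zero spatial mean.  The exclusion process
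$\eta_t\in\{0,1\}^{\T_N^2}$ has the generator
$$
LG(\eta)=\sum_{(y,z)}\big(1+b(y,z)^+\big)\,\eta(y)(1-\eta(z))
\big\{G(\eta^{yz})-G(\eta)\big\},
$$
where the sum is over oriented edges and $\eta^{yz}$ is $\eta$ with $\eta(y)$ and
$\eta(z)$ exchanged.  It is not reversible.  Its continuum counterpart is
\eqref{eq:pde} with $\e=1/N$ and
\begin{equation}\label{eq:sep}
I=[0,1],\qquad \fa(v)=v,\qquad \chi(v)=v(1-v).
\end{equation}

Diffusive hydrodynamic limits are known in various environments for which a single
particle is diffusive; see \cite{GJ}, and \cite{BM} for a non-reversible example.
To our knowledge no hydrodynamic limit has been proved in a critical environment.
Here the current is of non-gradient type, there is no self-duality, and the
environment has no microscopic scale beyond which it averages out.

\subsection{Main results and structure of the paper}

We write $\e=1/N$ in both models, let $\la=\la_N>0$ depend on $N$, and put
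$$
s^2=\frac{\la^2\log N}{2\pi},\qquad \bD=\sqrt{1+s^2}.
$$
Throughout the paper we assume that, as $N\to\infty$,
\begin{equation}\label{eq:regime}
\la\to\la_\infty\in[0,\infty),\qquad \bD^{-2}\to\kappa\in[0,1).
\end{equation}
Weak coupling corresponds to $\kappa>0$, and superdiffusion to $\kappa=0$.  The
limit equation is
\begin{equation}\label{eq:limit}
\partial_t\rho=\De\{\Phi(\rho)\},\qquad
\Phi'=\sqrt{\kappa(\fa')^2+(1-\kappa)(\chi')^2}.
\end{equation}
As $\Phi$ is Lipschitz and nondecreasing, \eqref{eq:limit} has a unique weakly
continuous distributional solution with values in $I$ for each measurable
$\rho_0:\T^2\to I$; see \cite{V}.  We fix $\rho_0$ and $T>0$, and use the norm
$$
\|z\|_{-1}^2=\Big(\int z\Big)^2+\int z\,(-\De)^{-1}z,
$$
where $(-\De)^{-1}$ annihilates constants.  It metrizes weak convergence of
$I$-valued functions.  Let $\pi_t$ be the function on $\T^2$ which equals
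$\eta_{tN^2/\bD}(y)$ on the square of side $1/N$ centered at $y/N$.

\begin{thm}\label{thm:particle}
Assume \eqref{eq:regime}, and let $\rho$ solve \eqref{eq:limit} with
\eqref{eq:sep}.  Suppose that $\|\pi_0-\rho_0\|_{-1}\to0$ in probability, where
$\eta_0$ may depend on the environment.  Then
$$
\limsup_{N\to\infty}\E\Big[\sup_{t\le T}\|\pi_t-\rho_t\|_{-1}^2\Big]
\le C\la_\infty^{1/16},
$$
with $C$ depending only on $T$.  In particular, if $\la\to0$, however slowly, then
$\pi$ converges in probability to $\rho$.
\end{thm}

\begin{thm}\label{thm:pde}
Assume \eqref{eq:regime}.  Let $v^\e$ solve \eqref{eq:pde} with $v^\e(0)=\rho_0$,
and let $\rho$ solve \eqref{eq:limit}.  Then
$$
\limsup_{N\to\infty}\E\Big[\sup_{t\le T}\|v^\e(t/\bD)-\rho_t\|_{-1}^2\Big]
\le C\la_\infty^{1/16},
$$
with $C$ depending only on $T,I,\fa,\chi$ and $\varrho$.
\end{thm}

When $\kappa=0$, the molecular coefficient $\fa'$ is forgotten and replaced by
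$|\chi'|$.  For the particle system this gives the following.

\begin{cor}
In Theorem \ref{thm:particle}, let $\la\to0$ and $\la^2\log N\to\infty$.  Then, on
the time scale $N^2/(\la\sqrt{\log N/2\pi})$, the density converges to the solution
of
$$
\partial_t\rho=\na\cdot\big(|1-2\rho|\na\rho\big).
$$
That is, $w=\rho-\frac12$ solves the signed porous medium equation
$\partial_tw=\De(w|w|)$.
\end{cor}

Thus a half filled region is invaded at finite speed, although all jump rates are
at least one.

\begin{rem}
For fixed small $\la$, the theorems identify the time scale, including the factor
$\sqrt{\log N}$, but identify the limit only up to the stated error.  We expect
this error to vanish, as \cite{ABK} shows for one particle in the plane, but we do
not prove it.  We also do not treat the gradient part of the white noise; see
\cite{ABK2} for one particle in a log-correlated potential.
\end{rem}

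In Section \ref{sec:2} we define approximate solutions of \eqref{eq:pde} and show
that the exclusion process stays near one of them.  The idea is to condition on a
coarse record of the whole trajectory.  This costs little entropy and makes the
mesoscopic density deterministic.  The conditional mean then solves the PDE up to a
small flux, which we estimate at each scale of the noise.  These estimates are
related to the entropy method \cite{GPV,KL} and to the multiscale replacement of
\cite{GJ2}.  In Section \ref{sec:3} we prove that approximate solutions converge,
by an $H^{-1}$ argument as in \cite{FS} with a corrected test function that depends
on the local density.  Section \ref{sec:4} constructs the correctors.  The
scale-by-scale recursion used there is due to \cite{CMOW}.  We give a complete
proof, since we need weighted estimates which are uniform in the density.

\section{Reduction to approximate solutions}\label{sec:2}

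The aim of this section is Proposition \ref{prop:red}, which reduces the exclusion
process to a perturbation of \eqref{eq:pde}.

\subsection{Stream function, scales and approximate solutions}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$ and $\la$.  The left
hand sides in the theorems are bounded, so we may assume that $\la$ is smaller than
a suitable constant, and that $N$ is large.  By \eqref{eq:regime},
$\bD\asymp\la\sqrt{\log N}$ and $\la^{-1}\lesssim\sqrt{\log N}$.  We denote moments
in the environment by $\|\cdot\|_p$, and norms on $\T^2$ or $[0,T]\times\T^2$ by
$\|\cdot\|_{L^p}$.

In both models the environment is given by a smooth centered Gaussian field $\psi$
on $\T^2$ with covariance $\la^2\sum_{k\ne0}C_N(k)e^{2\pi ik\cdot(x-x')}$.  For the
PDE, $\psi=\la\varrho^\e*\Psi$ and $C_N(k)=|\hat\varrho(k/N)|^2/(4\pi^2|k|^2)$.
For the lattice we take
$$
C_N(k)=\big\{4N^2\big(\sin^2(\pi k_1/N)+\sin^2(\pi k_2/N)\big)\big\}^{-1},
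\qquad |k_1|,|k_2|\le N/2,
$$
with a factor $\frac12$ for each $i$ such that $|k_i|=N/2$, and $C_N=0$ elsewhere.
The discrete free field is then realized by assigning $\psi(x/N)$ to the face with
center $x$.  In both cases $C_N$ has the symmetries of the square, and
$\E\psi^2=(1+o(1))s^2$.

Put $r_n=2^n/N$.  We write $\psi=\sum_{n\ge0}\psi_n$, where the \emph{shell}
$\psi_n$ contains the modes $\frac1{2r_n}<|k|\le\frac1{r_n}$ if $n\ge1$, and
$\psi_0$ contains the modes $|k|>N/2$.  The shells are independent, they vanish for
$2^n>N$, and
\begin{equation}\label{eq:shell}
\|\na^j\psi_n\|_8\lesssim\la r_n^{-j},\qquad j=0,1,2.
\end{equation}
Our mesoscopic scale is
$$
h=\exp(-\sqrt{\log N}).
$$
A quantity is called \emph{negligible} if it is $O(h^c(\log N)^C)$ for some
constants $c,C>0$.

Fix a constant $C_0$.  A \emph{weight} is a random field $W=\sum_nY_n$ such that
$Y_n\ge0$ depends on the environment only through $\psi_n$, and
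\begin{equation}\label{eq:weight}
\sum_n\sup_x\|Y_n(x)\|_4\le C_0\la^{1/4}.
\end{equation}

\begin{defn}\label{def:app}
Given a weight $W$ and a realization of $\psi$, a weakly continuous function
$v:[0,T]\times\T^2\to I$ is an \emph{approximate solution} if
\begin{equation}\label{eq:app}
\bD\,\partial_tv=\na\cdot q,\qquad q=\na\fa(v)+\psi J\na\chi(v)+R,
\end{equation}
in the sense of distributions, and there are functions $\dd,R'\ge0$ such that
$$
|\na v|\le\dd,\qquad |R|\le W\dd+R',\qquad
\|\dd\|_{L^2}^2\le C_0\bD,\qquad \int_0^T\|R'(t)\|_{L^{4/3}}dt\le h^{1/5}.
$$
\end{defn}

Since $\na\cdot(\psi J\na\chi(v))=\la\na\cdot(\chi(v)\xi^\e)$, the function
$v=v^\e(\cdot/\bD)$ satisfies \eqref{eq:app} with $R=0$.  Testing with $v$ gives
$\iint\fa'(v)|\na v|^2\lesssim\bD$.  Hence it is an approximate solution with
$W=0$.

For the exclusion process we assume that the environment satisfies
\begin{equation}\label{eq:env}
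\max|b|\le\log N,\qquad \sum_n\|\psi_n\|_{L^8}\le(\log N)^2,
\end{equation}
which has probability tending to one.  Let $P$ be the law of the process in a fixed
environment, started from a fixed configuration.

\begin{prop}\label{prop:red}
There are a constant $C_0$ and a weight $W$ with the following property.  If $N$ is
large and \eqref{eq:env} holds, then every event $\mathcal B$ with
$P(\mathcal B)\ge2e^{-N}$ contains a trajectory such that
$\sup_{t\le T}\|\pi_t-v_t\|_{-1}\lesssim h$ for some approximate solution $v$ with
coefficients \eqref{eq:sep}.
\end{prop}

In the rest of this section we use microscopic units, so that $x\in(\R/N\Z)^2$ and
$t\le T_N:=TN^2/\bD$.  On returning to macroscopic units, gradients and fluxes are
multiplied by $N$.  In particular, the bound required of $\dd$ becomes
$\int_0^{T_N}\!\int\dd^2\,dx\,dt\lesssim N^2$.

\subsection{Basic estimates for the conditioned process}

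Partition $\T_N^2$ into rectangular blocks with sides between $hN$ and $2hN$.  The
\emph{record} of a trajectory lists the number of particles in each block at each
time in $\sqrt N\,\Z\cap[0,T_N]$.  There are at most $\exp(N^{1.6})$ records.  The
number of jumps across the boundary of a block between two record times is
dominated by a Poisson variable of mean $N^{1.5}$.  Hence all these numbers are at
most $N^{1.6}$, except on an event of probability at most $e^{-N}$.  It follows
that $\mathcal B$ contains an event $\mathcal A$ on which they are at most
$N^{1.6}$, the record is constant, and $P(\mathcal A)\ge\exp(-N^{1.7})$.  Set
$$
Q=P(\cdot\mid\mathcal A),\qquad m_y=E_Q\eta_t(y),\qquad
c_{yz}=\mathrm{Cov}_Q(\eta_t(y),\eta_t(z)).
$$
Let $\eta^B$ denote the average of $\eta$ over a set $B$.  By construction, on
$\mathcal A$,
\begin{equation}\label{eq:block}
|\eta_t^B-E_Q\eta_t^B|\le2N^{-1/3}\quad\text{for all blocks $B$ and all }t\le T_N.
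\end{equation}

Let $\nu$ be the uniform measure on configurations and $\langle\cdot\rangle$ its
expectation.  Let $g_t^2$, with $g_t\ge0$, be the density of $\eta_t$ under $Q$
with respect to $\nu$.  Define
$$
d_{yz}=\big\langle(g_t(\eta^{yz})-g_t(\eta))^2\big\rangle^{1/2}.
$$
We orient each edge $e=(y,z)$ in a positive coordinate direction, and write
$d_e=d_{yz}$ and $b_e=b(y,z)$.  The instantaneous current through $e$ is
\begin{equation}\label{eq:current}
j_e=\big(1+\tfrac12|b_e|\big)(\eta(y)-\eta(z))+\tfrac12b_e(\eta(y)-\eta(z))^2.
\end{equation}
Let $\mathcal N_e(t)$ be the net number of jumps across $e$.  Since $dQ/dP$ is
bounded, $E_Q\mathcal N_e$ is Lipschitz in $t$.  We define $\mu_e$ by
$\frac d{dt}E_Q\mathcal N_e=E_Qj_e+\mu_e$.

\begin{lem}\label{lem:entropy}
We have
$$
\int_0^{T_N}\sum_ed_e^2\,dt\lesssim N^2,\qquad
\frac1{T_N}\int_0^{T_N}\Big(N^{-2}\sum_e|N\mu_e|^{4/3}\Big)^{3/4}dt\le N^{-1/20}.
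$$
\end{lem}

\begin{proof}
Since $b$ is divergence-free, $\nu$ is invariant.  Let $L_0$ be the generator with
$b=0$.  For every positive function $G$ and every function $g$,
$$
\Big\langle g^2\,\frac{-L_0G}{G}\Big\rangle\le\langle g(-L_0)g\rangle
\le\langle g(-L)g\rangle.
$$
Take $\epsilon>0$ and $V_t=-L_0g_t/(g_t+\epsilon)$.  Then
$\langle g(L+V_t)g\rangle\le0$ for all $g$, so the Feynman-Kac evolution contracts
$L^2(\nu)$.  Thus $E_{P_\nu}\exp\int_0^{T_N}V_t(\eta_t)dt\le1$, where $P_\nu$ is
the stationary law.  The entropy inequality gives
$$
\int_0^{T_N}\langle g_t^2V_t\rangle\,dt\le H(Q|P_\nu)\le N^2\log2+N^{1.7}.
$$
As $\epsilon\downarrow0$, the left hand side tends to
$\frac12\int\sum_ed_e^2\,dt$.  This proves the first bound.

For the second, let $\tau_e(t)$ be deterministic with $N^{-2}\sum_e\tau_e^4\le1$,
so that $|\tau_e|\le N^{1/2}$.  Put
$M=N^{-1.1}\sum_e\int\tau_e(d\mathcal N_e-j_e\,dt)$.  The jump rates are at most
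$1+\log N$, so the exponential martingale gives
$$
\log E_Pe^M\lesssim N^{-2.2}\log N\int_0^{T_N}\sum_e\tau_e^2\,dt
\lesssim N^{1.8}\log N.
$$
As $H(Q|P)\le N^{1.7}$, the entropy inequality yields
$\int\sum_e\tau_e\mu_e\,dt\lesssim N^{2.9}\log N$.  By duality, the quantity to be
estimated is $O(\bD N^{-0.1}\log N)$.
\end{proof}

We measure the local size of $d_e$ by the maximal function
$$
d(x)=\sup_{a\ge1}a^{-2}\sum_{e:\,\mathrm{dist}(e,x)\le a}d_e.
$$
The Hardy-Littlewood inequality and Lemma \ref{lem:entropy} give
\begin{equation}\label{eq:max}
\int_0^{T_N}\!\!\int d^2\,dx\,dt\lesssim N^2.
\end{equation}
For an integer $a\ge2$ and a site $y$, let $G_a(y)$ be the average of $c_{zz'}$
over the pairs $z\ne z'$ in $y+\{0,\dots,a-1\}^2$.  We extend $G_a$ to the
continuum by bilinear interpolation.  Let $H_a(x)$ be the maximum of $|G_a|$ over
the corners of the lattice square containing $x$.

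\begin{lem}\label{lem:cov}
Let $2\le a\le N^{1/2}$.\\
{\rm (i)} If the sites $y\ne z$ and $y'\ne z'$ are within distance $a$ of $x$, then
$$
|m_y-m_z|+|c_{yz}-c_{y'z'}|\lesssim a^2d(x).
$$
{\rm (ii)} We have $|\na G_a|\lesssim d\,(a^{-1}+H_a^{1/2})$.\\
{\rm (iii)} We have $H_a\le1$, and the space-time mean of $H_a^2$ is $O(h^2\bD)$.
\end{lem}

\begin{proof}
Suppose that $G(\eta^{yz})=G(\eta)$.  Changing variables and using Schwarz's
inequality, we get
\begin{equation}\label{eq:swap}
\begin{aligned}
\big|E_Q[(\eta_t(y)-\eta_t(z))G(\eta_t)]\big|
&=\tfrac12\big|\big\langle(\eta(y)-\eta(z))\,G\,
\big(g_t(\eta)^2-g_t(\eta^{yz})^2\big)\big\rangle\big|\\
&\le d_{yz}\,\big(E_Q[G(\eta_t)^2]\big)^{1/2}.
\end{aligned}
\end{equation}
The exchange of $y$ and $z$ is a product of exchanges along a path from $y$ to $z$,
in which each edge is used at most twice.  Each exchange preserves $\nu$, so
\begin{equation}\label{eq:path}
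d_{yz}\le2\sum_{e\in\text{path}}d_e.
\end{equation}
Taking $G=1$ and $G=\eta(w)-m_w$ in \eqref{eq:swap}, we obtain
\begin{equation}\label{eq:move}
|m_y-m_z|\le d_{yz},\qquad |c_{yw}-c_{zw}|\le d_{yz}\quad(w\ne y,z).
\end{equation}
Assertion (i) follows, since one pair is changed into the other by moving at most
two points.

For (ii), let $B$ be the square which defines $G_a(y)$.  We shift it by a unit
vector in $a$ steps.  Each step replaces the first site $z$ of a row by the site
$z'$ just past the end of that row.  Let $B'$ be the set of the other $a^2-1$ sites
at that step.  The average of the covariances over pairs changes by
$$
2a^{-2}E_Q\big[(\eta_t(z')-\eta_t(z))(\eta_t^{B'}-E_Q\eta_t^{B'})\big].
$$
We have $|\eta^{B'}-\eta^B|\lesssim a^{-1}$ and
$\mathrm{Var}_Q\,\eta_t^B\le a^{-2}+|G_a(y)|$.  By \eqref{eq:swap}, the change is
therefore $O(a^{-2}d_{zz'}(a^{-1}+|G_a(y)|^{1/2}))$.  By \eqref{eq:path}, the sum
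of $d_{zz'}$ over the rows is $O(a^2d(x))$ for $x$ near $y$.  This proves (ii).

For (iii), let $\bar d(z)$ be the average of $d_{zw}$ over the sites $w$ in the
block $B$ containing $z$.  For $y\ne z$, averaging \eqref{eq:move} over $w\in B$
and using \eqref{eq:block}, we get
$$
|c_{yz}|\le\big|\mathrm{Cov}_Q(\eta_t(y),\eta_t^B)\big|+|B|^{-1}+\bar d(z)
\lesssim N^{-1/3}+\bar d(z).
$$
Join the pairs of sites of each block by paths with at most one turn.  These have
length $O(hN)$, and each edge is used by $O((hN)^3)$ of them.  Hence
\eqref{eq:path} gives $\sum_z\bar d(z)^2\lesssim(hN)^2\sum_ed_e^2$.  By Jensen's
inequality and Lemma \ref{lem:entropy}, the space-time mean of $H_a^2$ is
$O(N^{-2/3}+(hN)^2/T_N)=O(h^2\bD)$.
\end{proof}

\subsection{Derivation of the approximate equation}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Put $\ell=\la^{-1/4}$.  Let $\varrho_\ell=\ell^{-2}\varrho(\cdot/\ell)$, and let
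$\bar\varrho$ be its convolution with the indicator of the centered unit square.
For an edge $e=(y,y+e_i)$ define the vector field $K_e$, and then $v$, by
$$
K_e(x)=e_i\int_0^1\bar\varrho(x-y-ue_i)\,du,\qquad
v(t,x)=\sum_ym_y(t)\,\bar\varrho(x-y).
$$
Then $0\le v\le1$ and $\sum_e|K_e|\lesssim1$.  By \eqref{eq:block} and
Poincar\'e's inequality on each block, the rescaled $v$ satisfies
$\|\pi_t-v_t\|_{-1}\lesssim h$ on $\mathcal A$.  It remains to show that it is an
approximate solution.

Since $\na\cdot K_e=\bar\varrho(\cdot-y)-\bar\varrho(\cdot-y-e_i)$, conservation of
particles and \eqref{eq:current} give
\begin{equation}\label{eq:cont}
\partial_tv=\na\cdot\sum_{e=(y,z)}
\Big\{\big(1+\tfrac12|b_e|\big)(m_z-m_y)-b_e\chi_e-\mu_e\Big\}K_e,
\end{equation}
where $\chi_e=\frac12(m_y+m_z)-m_ym_z-c_{yz}$.  We treat the three terms in turn.
Let $M_n(x)$ be the supremum of $|\na\psi_n|$ over the disc of radius $3\ell$ about
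$x$.  By \eqref{eq:shell} and the Sobolev inequality on unit squares,
$\|M_n(x)\|_4\lesssim\ell\la2^{-n}$.  Write $b=\sum_nb^n$, where $b^n$ comes from
$\psi_n$.  Then $|b_e^n|\le M_n(x)$ whenever $K_e(x)\ne0$.

\noindent{\it Step 1.}  We have
$\na v(x)=\sum_e(m_z-m_y)\,e_i\int_{e^*}\varrho_\ell(x-\cdot)$, where $e^*$ is the
dual edge.  This kernel differs from $K_e$ by $O(\ell^{-3})$, and both vanish
unless $|x-y|\le\ell+2$.  Since $|m_z-m_y|\le d_e$, we obtain $|\na v|\lesssim d$
and
$$
\sum_e\big(1+\tfrac12|b_e|\big)(m_z-m_y)K_e
=\na v+O\Big(\big(\ell^{-1}+\textstyle\sum_nM_n\big)d\Big).
$$

\noindent{\it Step 2.}  We treat the drift one shell at a time.  Put
$a_n=2\lceil2^{n/4}\rceil$ and $\bar\chi_n=\chi(v)-G_{a_n}$.  By Lemma
\ref{lem:cov}-(i),
$$
|\chi_e-\bar\chi_n(x)|\lesssim(\ell+a_n)^2d(x)\qquad\text{if }K_e(x)\ne0.
$$
Let $\tilde\psi_n$ be the convolution of $\bar\varrho$ with the function which is
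constant on each face and equals $\psi_n$ at its center.  By the definition of $b$,
$$
\sum_eb_e^nK_e=J\na\tilde\psi_n,\qquad |\tilde\psi_n-\psi_n|\lesssim\ell M_n.
$$
Consequently,
$$
-\sum_eb_e^n\chi_eK_e=-J\na(\bar\chi_n\tilde\psi_n)+\tilde\psi_nJ\na\bar\chi_n
+O\big((\ell+a_n)^2M_nd\big).
$$
The first term on the right is divergence-free and can be dropped from
\eqref{eq:cont}.  By Lemma \ref{lem:cov}-(ii), the second is
$$
\psi_nJ\na\chi(v)+O\Big(\big\{\ell M_n+|\psi_n|(a_n^{-1}+H_{a_n}^{1/2})\big\}d\Big).
$$

\noindent{\it Step 3.}  Summing over $n$ and returning to macroscopic units, we
obtain \eqref{eq:app} with $\dd=CNd$ and
\begin{align*}
W&=C\ell^{-1}+C\sum_n\big\{(\ell+a_n)^2M_n+a_n^{-1}|\psi_n|\big\},\\
R'&=C\,\dd\sum_n|\psi_n|H_{a_n}^{1/2}+N\Big|\sum_e\mu_eK_e\Big|.
\end{align*}
The bound on $\dd$ is \eqref{eq:max}.  The $n$-th summand of $W$ depends only on
$\psi_n$, and its $\|\cdot\|_4$ norm is $O(\la\ell^32^{-n/4})$.  Since
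$\la\ell^3=\ell^{-1}=\la^{1/4}$, \eqref{eq:weight} holds.  By Lemma
\ref{lem:cov}-(iii), $\|H_{a_n}^{1/2}\|_{L^8}\lesssim(h^2\bD)^{1/8}$.  By
H\"older's inequality and \eqref{eq:env}, the first term of $R'$ is thus
$O(h^{1/4}(\log N)^C)$ in $L^{4/3}$.  The second is $O(N^{-1/20})$ in
$L^1(0,T;L^{4/3})$ by Lemma \ref{lem:entropy}.  This completes the proof.
\end{proof}

\section{Convergence of approximate solutions}\label{sec:3}

In this section we work in macroscopic units, with general $\fa$ and $\chi$, and
prove the main theorems.

\subsection{Formulation of the result and proofs of Theorems \ref{thm:particle}
and \ref{thm:pde}}

\begin{thm}\label{thm:app}
Given a weight $W$, there is a function $Z_N\ge0$ of the environment such that
$\limsup_N\E Z_N\le C\la_\infty^{1/16}$ and every approximate solution satisfies
$$
\sup_{t\le T}\|v_t-\rho_t\|_{-1}^2\le C\|v_0-\rho_0\|_{-1}+Z_N.
$$
\end{thm}

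\begin{proof}[Proofs of Theorems \ref{thm:particle} and \ref{thm:pde}]
Theorem \ref{thm:pde} is the case $W=0$.  For Theorem \ref{thm:particle}, fix an
environment satisfying \eqref{eq:env} and an initial configuration, and let
$$
\mathcal B=\Big\{\sup_{t\le T}\|\pi_t-\rho_t\|_{-1}^2
>C\|\pi_0-\rho_0\|_{-1}+Z_N+h^{1/2}\Big\}.
$$
By Theorem \ref{thm:app}, for large $N$ no trajectory in $\mathcal B$ is within
$O(h)$ of an approximate solution.  Proposition \ref{prop:red} therefore shows that
$P(\mathcal B)<2e^{-N}$.  Since all the norms are bounded, the theorem follows by
taking expectations.
\end{proof}

\subsection{Correctors depending on the density}

Choose $n_*$ so that $r:=r_{n_*}\in(h^4/2,h^4]$, and put
$\psi^<=\sum_{n<n_*}\psi_n$ and $\psi^>=\psi-\psi^<$.  By \eqref{eq:shell},
\begin{equation}\label{eq:top}
\|\psi^>\|_2^2\lesssim\la^2\sqrt{\log N}\lesssim\la\bD,\qquad
\|\na\psi^>\|_2\lesssim\la/r.
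\end{equation}
Set
$$
\ga(v)=-\chi'(v)/\fa'(v),\qquad \ga_*=1+\max_I|\ga|,\qquad \de=\la^{1/4}.
$$
For a field $X(x,\ga)$ we write $X^\sharp(x)=\sup_{|\ga|\le\ga_*}|X(x,\ga)|$.
Repeated indices $i\in\{1,2\}$ are summed, and $|\cdot|$ is the Euclidean norm over
all components.  The next proposition is proved in Section \ref{sec:4}.

\begin{prop}\label{prop:corr}
There are a smooth deterministic function $D(\ga)$ and stationary fields
$\om^i,\si^i$ (scalar) and $f^i$ (vector), smooth in
$(x,\ga)\in\T^2\times[-\ga_*,\ga_*]$ and depending only on $\psi^<$, such that
$F^i=e_i+\na\om^i$ satisfies
\begin{equation}\label{eq:corr}
(1+\ga\psi^<J)F^i=D(\ga)e_i+J\na\si^i+f^i.
\end{equation}
Moreover, with
$\Xi=\om^\sharp+\si^\sharp+(\partial_\ga\om)^\sharp+(\partial_\ga\si)^\sharp$, we
have
\begin{gather}
\big|D(\ga)-\sqrt{1+\ga^2s^2}\big|\le(C\de+o(1))\bD,\label{eq:D}\\
\|f^\sharp\|_2^2\lesssim\de^{1/2}\bD,\qquad
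\|\om^\sharp\|_2^2\lesssim\de^{-3/2}\bD r^2,\qquad
\|YF^\sharp\|_2^2\lesssim\de^{-3/2}\bD\,\|Y\|_4^2,\label{eq:sharp}\\
\sup|D'|+\|F^\sharp\|_4+r^{-1}\|\Xi\|_4\le(\log N)^C,\label{eq:crude}
\end{gather}
where $Y$ is any random variable depending on a single shell.
\end{prop}

\subsection{Proof of Theorem \ref{thm:app}}

\noindent{\it Step 1.}  We first fix the environment.  Put
$$
Z=\bD^{-1/2}\big(\|f^\sharp\|_{L^2}+\|WF^\sharp\|_{L^2}+\|\psi^>\|_{L^2}
+\|\om^\sharp\na\psi^>\|_{L^2}\big).
$$
By \eqref{eq:weight}, \eqref{eq:top}, \eqref{eq:sharp} and the independence of
$\om$ and $\psi^>$,
$$
\E Z\lesssim\de^{1/4}+\la^{1/4}\de^{-3/4}+\la^{1/2}+\la\de^{-3/4}
\lesssim\la^{1/16}.
$$
By Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:good}
\|\psi^<\|_{L^8}+\|\psi^>\|_{L^8}+\|W\|_{L^4}+\|F^\sharp\|_{L^4}
+r^{-1}\|\Xi\|_{L^4}\le(\log N)^C.
\end{equation}
Off this event we let $Z_N$ be a large constant.  From now on we assume
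\eqref{eq:good}.  Then $\|q\|_{L^1}\le(\log N)^C$, and $h^{-3}\|\Xi\|_{L^4}$ is
negligible.

\noindent{\it Step 2.}  Let $S=e^{h^2\De}$ and $z=v-\rho$, and define
$$
\theta=S(-\De)^{-1}z,\qquad \bar\ga=\ga(Sv),\qquad
u=\theta+\om^i(x,\bar\ga)\,\partial_i\theta.
$$
The gradient of the Green function is integrable and $z$ is bounded.  Hence, using
the equations for $v$ and $\rho$ for the time derivatives,
\begin{gather*}
|\na\theta|+|\De\theta|\lesssim1,\qquad
|\na^2\theta|+|\na\bar\ga|\lesssim h^{-1},\\
|\partial_t\na\theta|+|\partial_t\bar\ga|\lesssim h^{-3}(1+\|q(t)\|_{L^1}).
\end{gather*}
Also $\|v-Sv\|_{L^2}\lesssim h\|\dd\|_{L^2}$.  As $v$ is bounded, it follows that
\begin{equation}\label{eq:freeze}
\|\ga(v)-\bar\ga\|_{L^8}\ \text{ is negligible.}
\end{equation}
Below, $F$, $\si$ and $f$ are evaluated at $(x,\bar\ga)$, and $\na\si^i$ is the
gradient in the first variable.  The chain rule gives
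\begin{equation}\label{eq:gradu}
\na u=F^i\partial_i\theta+O(\Xi/h),\qquad
\partial_i\theta\,\na\si^i=\na\big\{\si^i(x,\bar\ga)\partial_i\theta\big\}+O(\Xi/h).
\end{equation}
The function $u$ is Lipschitz in $x$ and absolutely continuous in $t$, so we can
test \eqref{eq:app} with it.  We have $|u-\theta|\lesssim\om^\sharp$ and
$|\partial_t(u-\theta)|\lesssim\Xi h^{-3}(1+\|q(t)\|_{L^1})$.  Therefore, up to a
negligible error,
\begin{equation}\label{eq:weak}
\Big[\int v\theta\Big]_0^t-\iint v\,\partial_t\theta
=-\frac1{\bD}\iint q\cdot\na u,
\end{equation}
where $\iint$ denotes the integral over $[0,t]\times\T^2$.

\noindent{\it Step 3.}  Put $p=\na\fa(v)$, so that $|p|\lesssim\dd$ and
$\na\chi(v)=-\ga(v)p$.  Then
$$
q\cdot\na u=p\cdot(1+\ga(v)\psi^<J)\na u+\psi^>\na u\cdot J\na\chi(v)+R\cdot\na u.
$$
We estimate the three terms, starting from the last.

By \eqref{eq:gradu}, $\iint W\dd|\na u|$ is $O(\|WF^\sharp\|_{L^2}\|\dd\|_{L^2})
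=O(Z\bD)$ plus a negligible term.  The integral $\iint R'|\na u|$ is negligible,
because $\sup_t\|\na u(t)\|_{L^4}\le(\log N)^C$.

Since $J\na\chi(v)$ is divergence-free,
$$
\iint\psi^>\na u\cdot J\na\chi(v)
=\iint\big\{\psi^>\na\theta-(u-\theta)\na\psi^>\big\}\cdot J\na\chi(v)=O(Z\bD).
$$

In the first term, replacing $\ga(v)$ by $\bar\ga$ costs at most a constant times
$$
\|\ga(v)-\bar\ga\|_{L^8}\|\psi^<\|_{L^8}\|\na u\|_{L^4}\|\dd\|_{L^2},
$$
which is negligible.  By \eqref{eq:gradu}, replacing $\na u$ by
$F^i\partial_i\theta$ has a negligible cost as well.  By \eqref{eq:corr}, we are
left with
$$
\iint p\cdot\big\{D(\bar\ga)\na\theta+\partial_i\theta\,J\na\si^i
+\partial_i\theta\,f^i\big\}.
$$
The term with $f$ is $O(Z\bD)$.  The term with $\si$ is negligible by
\eqref{eq:gradu}, because the gradient $p$ is orthogonal to every rotated gradient.
Finally, by \eqref{eq:crude} and \eqref{eq:freeze}, replacing $D(\bar\ga)$ by
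$D(\ga(v))$ has a negligible cost.

Let $\hat\Phi$ be a primitive of $D(\ga(\cdot))\fa'/\bD$.  We have shown that the
right hand side of \eqref{eq:weak} equals
$$
-\iint\na\hat\Phi(v)\cdot\na\theta+O(Z)+o(1)
=\iint\hat\Phi(v)\De\theta+O(Z)+o(1).
$$
By \eqref{eq:D} and \eqref{eq:regime}, $|\hat\Phi'-\Phi'|\le C\de+o(1)$ on $I$.
As $\De\theta$ is bounded, we conclude that
\begin{equation}\label{eq:weak2}
\Big[\int v\theta\Big]_0^t-\iint v\,\partial_t\theta
=\iint\Phi(v)\De\theta+O(Z+\de)+o(1).
\end{equation}
Here $o(1)$ is deterministic, and uniform in $t$ and $v$.

\noindent{\it Step 4.}  The function $\rho$ satisfies \eqref{eq:weak2} with no
error.  We subtract the two identities.  Since $S(-\De)^{-1}$ is symmetric and
$-\De\theta=Sz-\int z_0$ by conservation of mass, we get
$$
\frac12\Big[\int z\,S(-\De)^{-1}z\Big]_0^t
+\iint(\Phi(v)-\Phi(\rho))\Big(Sz-\int z_0\Big)=O(Z+\de)+o(1).
$$
Now $\|Sz-z\|_{L^2}\le\|Sv-v\|_{L^2}+\|S\rho-\rho\|_{L^2}=o(1)$, and
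$0\le\int z(1-S)(-\De)^{-1}z\lesssim h^2$.  Thus $S$ can be removed in both places.
Since $(\Phi(v)-\Phi(\rho))z\ge0$ and $|\int z_0|\le\|z_0\|_{-1}\lesssim1$, we
arrive at
$$
\sup_{t\le T}\|z_t\|_{-1}^2\le C\|z_0\|_{-1}+C(Z+\de)+o(1).
$$
By Step 1, this proves the theorem. \qed

\section{Proof of Proposition \ref{prop:corr}}\label{sec:4}

We first construct the corrector for a single value of $\ga$, following the
recursion of \cite{CMOW}, and then glue finitely many of these.

\subsection{Correctors for a fixed parameter}

\begin{lem}\label{lem:fixed}
For each $|\ga|\le\ga_*$ there are a constant $D\ge1$ and smooth stationary fields
$\om,\si,f$, depending only on $\psi^<$, which satisfy \eqref{eq:corr} and
\begin{gather*}
D^2=1+(1+O(\la^2))\,\ga^2\,\E(\psi^<)^2,\qquad
\|\om\|_4+\|\si\|_4\lesssim\la r,\\
\|f\|_2^2\lesssim\la^2D,\qquad \|YF\|_2^2\lesssim D\|Y\|_4^2,\qquad
\|F\|_4\lesssim D^C,
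\end{gather*}
for every random variable $Y$ depending on a single shell.
\end{lem}

\begin{proof}
{\it Step 1.}  Let $A_n=1+\ga\sum_{m<n}\psi_mJ$.  We construct, by induction on
$n\le n_*$, fields depending only on $\psi_0,\dots,\psi_{n-1}$ such that
\begin{equation}\label{eq:ind}
A_nF_n^i=D_ne_i+J\na\si_n^i+f_n^i,\qquad F_n^i=e_i+\na\om_n^i.
\end{equation}
We start from $D_0=1$ and $\om_0=\si_0=f_0=0$.  Put $\zeta=\ga\psi_n$ and
$w_n=\E\zeta^2\lesssim\la^2$.  By the Helmholtz decomposition, there are mean zero
fields $\alpha^j,\beta^j$ with
$$
D_n\na\alpha^j+\zeta Je_j=J\na\beta^j.
$$
The field $\na\alpha^j$ is obtained from $\zeta$ by the Fourier multiplier
$-D_n^{-1}|k|^{-2}(k\cdot Je_j)k$.  Since $C_N$ has the symmetries of the square
and this multiplier is even in $k$,
\begin{equation}\label{eq:moments}
\E[\zeta J\na\alpha^j]=\frac{w_n}{2D_n}e_j,\qquad
\sum_j\E[\partial_i\alpha^j\partial_l\alpha^j]=\frac{w_n}{2D_n^2}1_{i=l},\qquad
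\E[\partial_i\alpha^j\na\zeta]=0.
\end{equation}
Let $U_{ij}=1_{i=j}+\partial_i\alpha^j$, and define
\begin{align*}
D_{n+1}&=D_n+\frac{w_n}{2D_n},&
\om_{n+1}^j&=\alpha^j+\om_n^iU_{ij},\\
\si_{n+1}^j&=\beta^j+(\si_n^i+\zeta\om_n^i)U_{ij},&
f_{n+1}^j&=f_n^iU_{ij}+g^j,
\end{align*}
where
$$
g^j=\Big(\zeta J\na\alpha^j-\frac{w_n}{2D_n}e_j\Big)
+(\om_n^iA_n-\si_n^iJ)\na\partial_i\alpha^j-\om_n^iU_{ij}J\na\zeta.
$$
Then
\begin{equation}\label{eq:F}
F_{n+1}^j=F_n^iU_{ij}+\om_n^i\na\partial_i\alpha^j,
\end{equation}
and \eqref{eq:ind} gives
\begin{align*}
A_nF_{n+1}^j&=D_n(e_j+\na\alpha^j)+J\na(\si_n^iU_{ij})+f_n^iU_{ij}
+(\om_n^iA_n-\si_n^iJ)\na\partial_i\alpha^j,\\
\zeta JF_{n+1}^j&=\zeta J(e_j+\na\alpha^j)+J\na(\zeta\om_n^iU_{ij})
-\om_n^iU_{ij}J\na\zeta.
\end{align*}
The sum of these two identities is \eqref{eq:ind} for $n+1$.  We take the fields at
$n=n_*$.

\noindent{\it Step 2.}  We have
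$w_n\le D_{n+1}^2-D_n^2\le(1+C\la^2)w_n$.  This gives the formula for $D$, and also
$\|A_n\|_4\lesssim D_n$ and $D_{n+1}\le(1+C\la^2)D_n$.  By Gaussianity and the
location of the Fourier modes,
$$
D_n\|\alpha\|_4+\|\beta\|_4\lesssim r_n\sqrt{w_n},\qquad
D_n\|\na\alpha\|_4\lesssim\sqrt{w_n},\qquad
D_n\|\na^2\alpha\|_4+\|\na\zeta\|_4\lesssim\frac{\sqrt{w_n}}{r_n}.
$$
The last bound is used only for $n\ge1$, as $\om_0=\si_0=0$.  Since the new shell
is independent of the earlier ones,
\begin{align*}
\|\om_{n+1}\|_4&\le(1+C\la)\|\om_n\|_4+C\la r_n/D_n,\\
\|\si_{n+1}\|_4&\le(1+C\la)\|\si_n\|_4+C\la\|\om_n\|_4+C\la r_n.
\end{align*}
As $r_{n+1}=2r_n$ and $\la$ is small, induction yields
$$
D_n\|\om_n\|_4+\|\si_n\|_4\lesssim\la r_n.
$$
It follows that
\begin{equation}\label{eq:g}
\|g\|_2+\|\om_n^i\na\partial_i\alpha\|_4\lesssim\la\sqrt{w_n}/D_n.
\end{equation}
By \eqref{eq:moments}, both fields in \eqref{eq:g} have mean zero conditionally on
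the earlier shells.

\noindent{\it Step 3.}  Consider, for $n\ge n_0$, any recursion
$X_{n+1}^j=X_n^iU_{ij}+\tilde g^j$ in which $X_n$ depends only on the earlier
shells, and $\tilde g$ is conditionally centered with
$\|\tilde g\|_2\lesssim\la\sqrt{w_n}/D_n$.  By \eqref{eq:moments},
$$
\sum_j\E|X_n^iU_{ij}|^2=\Big(1+\frac{w_n}{2D_n^2}\Big)\E|X_n|^2
=\frac{D_{n+1}}{D_n}\,\E|X_n|^2.
$$
Only $X_n^i\partial_i\alpha^j$ contributes to the cross term with $\tilde g^j$.
Hence $x_n=\E|X_n|^2/D_n$ satisfies
$$
x_{n+1}\le x_n+C(\la\sqrt{x_n}+\la^2)\,w_nD_n^{-5/2}.
$$
Since $\sum_nw_nD_n^{-5/2}=2\sum_n(D_{n+1}-D_n)D_n^{-3/2}\lesssim1$, we get
\begin{equation}\label{eq:x}
\max_nx_n\le2x_{n_0}+C\la^2.
\end{equation}
Taking $X=f$ and $X=F$ with $n_0=0$ gives $\|f_n\|_2^2\lesssim\la^2D_n$ and
$\|F_n\|_2^2\lesssim D_n$.

Let $Y$ depend only on $\psi_m$, with $\|Y\|_4=1$.  If $m\ge n_*$, the bound on
$YF$ follows from independence.  Otherwise, \eqref{eq:F} and independence give
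$\|YF_{m+1}\|_2\lesssim\|F_m\|_2+1\lesssim\sqrt{D_m}$.  We then apply \eqref{eq:x}
to $X_n=YF_n$ with $n_0=m+1$, which is allowed by the $\|\cdot\|_4$ bound in
\eqref{eq:g}.

Finally, $F_n$ is a martingale.  By Burkholder's inequality and \eqref{eq:F},
$$
\|F_n\|_4^2\lesssim1+\sum_{m<n}\frac{w_m}{D_m^2}\big(1+\|F_m\|_4^2\big).
$$
Since $\sum_{m<n}w_m/D_m^2\lesssim\log D_n$, Gronwall's lemma gives
$\|F_n\|_4\lesssim D_n^C$.
\end{proof}

\subsection{Dependence on the parameter}

Let $\Gamma$ be the set of points $\pm\ga_*(1-\de)^j$, $j\ge0$, of modulus at least
$\de/\bD$.  For $\tau\in\Gamma$, denote by $D_\tau,\om_\tau,\si_\tau,f_\tau,F_\tau$
the objects of Lemma \ref{lem:fixed} with parameter $\tau$.  Since
$D_\tau\lesssim1+|\tau|\bD$,
\begin{equation}\label{eq:sum}
\#\Gamma\le\sum_{\tau\in\Gamma}D_\tau
\lesssim\de^{-1}\big(\log(\bD/\de)+\bD\big)\lesssim\de^{-3/2}\bD.
\end{equation}

On the interval $|\ga/\tau-1|<2\de$ we use the identity
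$$
1+\ga\psi^<J=\frac\ga\tau(1+\tau\psi^<J)+\Big(1-\frac\ga\tau\Big).
$$
It moves the mismatch between $\ga$ and $\tau$ from the large coefficient $\psi^<$
to the molecular diffusion.  It shows that \eqref{eq:corr} holds on this interval
with
$$
\om=\om_\tau,\qquad \si=\frac\ga\tau\si_\tau,\qquad D=\frac\ga\tau D_\tau,\qquad
f=\frac\ga\tau f_\tau+\Big(1-\frac\ga\tau\Big)F_\tau.
$$
The supremum of $|f|^2$ over the interval has expectation
$O((\la^2+\de^2)D_\tau)=O(\de^2D_\tau)$.  On the interval $|\ga|<2\de/\bD$ we take
$\om=\si=0$, $D=1$ and $f^i=\ga\psi^<Je_i$.  Here the supremum of $|f|^2$ has
expectation $O(\de^2)$.  On each interval $D$ satisfies \eqref{eq:D}, because
$\E(\psi^<)^2=(1+o(1))s^2$ by \eqref{eq:top}.

These intervals cover $[-\ga_*,\ga_*]$.  Choose a smooth partition of unity
subordinate to them, with derivatives $O(\bD/\de^2)$, and form the corresponding
convex combination of the above choices of $(\om,\si,D,f)$.  The relations
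\eqref{eq:corr} and \eqref{eq:D} are preserved.  We bound each supremum over $\ga$
of a square by the sum over the intervals.  Lemma \ref{lem:fixed} and
\eqref{eq:sum} then give \eqref{eq:sharp}.  They also give \eqref{eq:crude}, since
$\bD$ and $\de^{-1}$ are bounded by powers of $\log N$.  This completes the proof of
Proposition \ref{prop:corr}. \qed

\end{document}
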